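\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\PSPACE{\textup{\textsf{PSPACE}}}
\def\NP{\textup{\textsf{NP}}}
\def\In{\operatorname{\tt in}}
\def\cut{\operatorname{\tt cut}}
\def\dg{\operatorname{\tt deg}}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\GL{\operatorname{GL}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\C{\mathcal{C}}
\def\inv{^{-1}}
\let\phi\varphi
\let\epsilon\varepsilon

\title{On the complexity of the orbit problem\\ for subgroups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Deciding whether two finitely generated subgroups of a free group are related by an automorphism is shown to be \PSPACE-complete, for each fixed free group of rank at least three. The hard instances are Whitehead minimal. They miss strict Whitehead minimality, which is generic and makes the problem easy, by a single Whitehead move. We also prove, with no complexity assumption, that exponentially many Whitehead automorphisms may be needed to pass from one subgroup to the other. In rank two, we solve the problem in polynomial time for subgroups of infinite index, and we show that it is at least as hard as graph isomorphism for subgroups of finite index.
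\end{abstract}

\section{Introduction}

This paper is about the worst-case complexity of the \emph{orbit problem} for finitely generated subgroups of a free group $F(A)$: given $H$ and $K$, decide whether $K=\phi(H)$ for some automorphism $\phi$ of $F(A)$. The subgroups may be specified by generators or by their Stallings graphs, since each description is computed from the other in polynomial time.

Whitehead \cite{Whitehead} solved the corresponding problem for words in 1936, and Gersten \cite{Gersten} extended his method to subgroups in 1984. The algorithm has two stages. The first replaces $H$ and $K$ by elements of least size in their orbits, called \emph{Whitehead minimal}. The second explores the minimal elements of the orbit of $H$ in search of $K$. Roig, Ventura and Weil \cite{RVW} showed that the first stage can be carried out in polynomial time, so the complexity of the problem is that of the second stage.

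The known results on the second stage are upper bounds in special cases. For words, it takes polynomial time in rank two (Myasnikov and Shpilrain \cite{MS}, Khan \cite{Khan}), and in every fixed rank under a hypothesis on the numbers of occurrences of the letters (Lee \cite{Lee}). It was conjectured in \cite{MS} that no hypothesis is needed; see the survey \cite{Shpilrain}. On typical inputs there is nothing to explore. Indeed Kapovich, Schupp and Shpilrain \cite{KSS} proved that a random word is \emph{strictly} Whitehead minimal, and Bassino, Nicaud and Weil \cite{BNW} proved the same for a random subgroup, in both the graph-based and the word-based distributions. For arbitrary subgroups, Gersten's algorithm runs in exponential time, and to our knowledge no hardness result was available.

We prove that the orbit problem for subgroups is \PSPACE-complete in every fixed rank $r\ge3$ (Theorem~\ref{thm: pspace}). So it has no polynomial-time algorithm unless $\textsf{P}=\PSPACE$, and it is not in \NP\ unless $\NP=\PSPACE$. The hard instances are as close as possible to the generic ones: they satisfy all but one of the inequalities which characterize strict minimality, and the last one is an equality. We also prove an unconditional lower bound. Two subgroups of size $n$ may lie in the same orbit although every sequence of Whitehead automorphisms from one to the other has length $2^{\Omega(n)}$ (Theorem~\ref{thm: exponential}).

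All these subgroups have infinite index. For such subgroups, rank three is exactly where the difficulty starts, since we give a polynomial-time algorithm in rank two. There remain the finite index subgroups in rank two, that is, square-tiled surfaces up to the action of $\GL_2(\Z)$. We show that this case is at least as hard as graph isomorphism (Theorem~\ref{thm: rank two}), but we do not determine its exact complexity.

The main construction rests on the following observation. The automorphism $t\mapsto t\bar a$ acts on a Stallings graph by moving the terminal vertices of all the $t$-edges at once along $a$-edges. If one of them finds no such edge, the graph grows. These vertices therefore behave like tokens which move in step through an inverse automaton, and such tokens can simulate a Turing machine. The simulation itself is not new: it comes from the work of Kozen \cite{Kozen}, Lewis and Papadimitriou \cite{LP}, and Birget, Margolis, Meakin and Weil \cite{BMMW}, who proved that the intersection problem for inverse automata is \PSPACE-complete. Our task is to make the legal moves of the tokens account for \emph{all} the automorphisms between two subgroups. We do so by tying the tokens to a long cycle whose factors of length two are equidistributed. This is the property which makes random words strictly minimal in \cite{KSS,BNW}.

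\section{Preliminaries}

Throughout, $A$ is an alphabet with $r\ge2$ letters, $\bar x$ is the inverse of $x$ in $F(A)$, and $\tilde A=A\cup\bar A$. We write $[n]=\{1,\dots,n\}$. Automorphisms act on the left, and $\Out(F(A))$ is the group of automorphisms modulo the inner ones.

\subsection{Stallings graphs}

An \emph{$A$-graph} is a finite directed graph with edges labeled in $A$. Its \emph{size} $|\Gamma|$ is its number of vertices. An $a$-edge crossed backwards reads $\bar a$. The graph is \emph{folded} if each letter $x\in\tilde A$ can be read in at most one way from each vertex $p$; the vertex reached, if any, is written $p\cdot x$. We let $\In(p)\subseteq\tilde A$ be the set of letters by which one can enter $p$, so that $\bar x\in\In(p)$ exactly when $p\cdot x$ is defined. A graph is \emph{cyclically reduced} if it is connected and folded and $|\In(p)|\ge2$ for every vertex $p$.

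Isomorphisms preserve labels, and we identify isomorphic graphs. An isomorphism between connected folded graphs is determined by the image of one vertex, so isomorphism is tested in polynomial time.

Reading the loops at a vertex gives a bijection between cyclically reduced graphs and conjugacy classes of non-trivial finitely generated subgroups of $F(A)$, computable in polynomial time in both directions \cite{Stallings}. The subgroups have finite index exactly when $\In(p)=\tilde A$ for all $p$; we then say that the graph has finite index. Through this bijection, $\Out(F(A))$ acts on cyclically reduced graphs. To compute $\phi\Gamma$, one replaces each $a$-edge by a path reading $\phi(a)$, folds, and repeatedly deletes the vertices of valency~1.

\subsection{Whitehead minimality}

A cyclically reduced graph $\Gamma$ is \emph{(Whitehead) minimal} if $|\phi\Gamma|\ge|\Gamma|$ for all $\phi$. A \emph{relabeling} is an automorphism which permutes $\tilde A$. As in \cite{BNW}, a \emph{descriptor} is a pair $(Y,v)$ with $v\in Y\subseteq\tilde A$, $\bar v\notin Y$ and $2\le|Y|\le2r-2$. It defines an automorphism $\tau_{Y,v}$ which fixes $v$. Any letter $x\ne v,\bar v$ is multiplied on the right by $v$ if $x\in Y$, and on the left by $\bar v$ if $\bar x\in Y$. The \emph{complementary} descriptor $(\tilde A\setminus Y,\bar v)$ defines the same element of $\Out(F(A))$. The \emph{Whitehead automorphisms} are the relabelings, the conjugations by a letter and the $\tau_{Y,v}$.

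Let $\cut(\Gamma,Y)$ be the number of vertices $p$ such that $\In(p)$ meets both $Y$ and its complement, and let $\dg(\Gamma,v)$ be the number of vertices $p$ such that $v\in\In(p)$. By \cite[Proposition 2.4]{RVW}, every cyclically reduced graph satisfies
\begin{equation}\label{eq: cut}
|\tau_{Y,v}\Gamma|-|\Gamma|=\cut(\Gamma,Y)-\dg(\Gamma,v).
\end{equation}
We call the descriptor \emph{level} for $\Gamma$ if this number is $0$. The graph is \emph{strictly minimal} if this number is positive for all descriptors. We use Gersten's peak reduction theorem in the following form \cite{Gersten}; see also \cite{Kalajdzievski,BFH}.

\begin{theorem}[Gersten]\label{thm: gersten}
Let $\Gamma$ be a cyclically reduced graph.
\begin{enumerate}
\item If no Whitehead automorphism decreases the size of $\Gamma$, then $\Gamma$ is minimal.
\item If $\Gamma$ and $\phi\Gamma$ are minimal, then $\phi$ is a product $\tau_k\cdots\tau_1$ of Whitehead automorphisms such that $|\tau_i\cdots\tau_1\Gamma|=|\Gamma|$ for all $i$.
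\end{enumerate}
\end{theorem}

Relabelings preserve size, and conjugating some $\tau_{Y,v}$ by a relabeling gives an automorphism of the same form. So in the second statement we may write, in $\Out(F(A))$,
\begin{equation}\label{eq: factorization}
\phi=\sigma\,\tau_k\cdots\tau_1,
\end{equation}
where $\sigma$ is a relabeling and each $\tau_i$ is given by a level descriptor for $\tau_{i-1}\cdots\tau_1\Gamma$.

\subsection{The orbit problem}

Conjugate subgroups are in the same orbit. Leaving aside the trivial subgroup, the orbit problem thus asks whether two cyclically reduced graphs $\Gamma$ and $\Gamma'$ satisfy $\Gamma'=\phi\Gamma$ for some $\phi$. The upper bound is a direct consequence of Gersten's theorem.

\begin{proposition}\label{prop: upper}
The orbit problem is in \PSPACE, even if $A$ is part of the input.
\end{proposition}

\begin{proof}
A minimal graph in a given orbit is computed in time polynomial in the size and the rank \cite{RVW}, so we may assume that $\Gamma$ and $\Gamma'$ are minimal. Guess Whitehead automorphisms one at a time and apply them to $\Gamma$, storing only the current graph. Reject if the size changes, and accept if $\Gamma'$ is reached. By Theorem~\ref{thm: gersten}, this is a correct non-deterministic algorithm. It uses polynomial space, and we conclude by Savitch's theorem \cite{Savitch}.
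\end{proof}

\section{The case of rank at least three}\label{sec: three}

In this section $r\ge3$ is fixed. The two theorems below follow from one construction, described in Sections~\ref{sec: tokens} and~\ref{sec: graphs}.

\begin{theorem}\label{thm: pspace}
The orbit problem for finitely generated subgroups of $F(A)$ is \PSPACE-complete. It is already \PSPACE-hard for minimal graphs of infinite index which have a trivial stabilizer in $\Out(F(A))$ and, up to complement, only one level descriptor.
\end{theorem}

\begin{theorem}\label{thm: exponential}
There is a constant $\eta>0$ with the following property. For every large enough $n$, there are minimal graphs $\Gamma$ and $\Gamma'$ of size at most $n$, in the same orbit, such that no product of fewer than $2^{\eta n}$ Whitehead automorphisms maps $\Gamma$ to $\Gamma'$.
\end{theorem}

In Theorem~\ref{thm: exponential}, the sizes of the intermediate graphs are not restricted. We fix three distinct letters $a,b,t\in A$, and we let $A_0=A\setminus\{t\}$.

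\subsection{Tokens and partial injections}\label{sec: tokens}

A \emph{token system} consists of a finite set $P$, an integer $m$ with $4r^2\le m\le|P|$, and partial injections $\rho_1,\dots,\rho_s$ of $P$ ($s\ge1$), called \emph{rules}. A \emph{placement} is a tuple $c=(c_1,\dots,c_m)$ of distinct elements of $P$; we think of $c_i$ as the position of the $i$-th token. The \emph{transition graph} $\T$ has the placements as vertices. It has an edge labeled $j$ from $c$ to $\rho_j(c)$ whenever $\rho_j$ is defined on all the entries of $c$. Components are always taken in the undirected sense, and a \emph{sink} is a vertex with no outgoing edge. The next observation is classical, see \cite{LP}.

\begin{lemma}\label{lm: sink}
Suppose that a component of $\T$ contains a sink and that each of its vertices has at most one outgoing edge. Then it is a tree, and each of its maximal directed paths ends at this sink.
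\end{lemma}

\begin{proof}
If the component has $N$ vertices and $k\ge1$ sinks, it has $N-k$ edges. As it is connected, $k=1$ and it is a tree. A maximal directed path in a finite tree ends at a sink.
\end{proof}

We now encode the system in a folded graph $\Delta$, labeled by $a$ and $b$ only. It has two components $\Delta_0$ and $\Delta_1$. Write $P=\{p_1,\dots,p_N\}$.
\begin{itemize}
\item The vertices of $\Delta_0$ are $0,\dots,s+1$. They form an $a$-labeled cycle in this order, and each of $1,\dots,s$ carries a $b$-loop.
\item The vertices of $\Delta_1$ are the pairs $(p,j)$ with $p\in P$ and $0\le j\le s+1$. For $j\le s$, there is an $a$-edge from $(p,j)$ to $(p,j+1)$. For $1\le j\le s$, there is a $b$-edge from $(p,j)$ to $(\rho_j(p),j)$ whenever $\rho_j(p)$ is defined. For $j\in\{0,s+1\}$ and $i<N$, there is a $b$-edge from $(p_i,j)$ to $(p_{i+1},j)$.
\end{itemize}
Both components are cyclically reduced. In $\Delta$, the vertex $(p_1,0)$ is the only one at which no edge ends. In $\Delta_0$, the vertex $0$ is the only one without a loop whose successor has a loop. Thus $\Delta$ has no non-trivial automorphism.

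A \emph{configuration} is a tuple of $m+1$ vertices of $\Delta$ of the form
\[
c^{(j)}=\big(j,(c_1,j),\dots,(c_m,j)\big),
\]
where $c$ is a placement and $0\le j\le s+1$. Its entries are distinct. For a configuration $\gamma$ and a letter $x$, we define $\gamma\cdot x$ entry by entry, provided $x$ can be read from every entry. We have $c^{(j)}\cdot a=c^{(j+1)}$ if $j\le s$, and $c^{(j)}\cdot b=\rho_j(c)^{(j)}$ if $1\le j\le s$ and $\rho_j(c)$ is defined. These moves and their inverses are the only ones, because $\Delta_0$ forbids $b$ and $\bar b$ when $j\in\{0,s+1\}$.

The configurations are therefore the vertices of a folded graph $\C$. It is obtained from $\T$ by stretching each vertex $c$ into an $a$-labeled path $c^{(0)},\dots,c^{(s+1)}$. In particular, $c^{(0)}$ and $d^{(0)}$ are connected in $\C$ if and only if $c$ and $d$ are connected in $\T$, and the component of $c^{(0)}$ is a tree if and only if that of $c$ is a tree.

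\subsection{From tokens to Stallings graphs}\label{sec: graphs}

Let $q=|\tilde A_0|=2r-2$. Consider the directed graph on $\tilde A_0$ with an edge from $x$ to $y$ whenever $y\ne\bar x$. It is connected, and all its in- and out-degrees are $q-1$. An Eulerian circuit gives a cyclically reduced word $z$ of length $q(q-1)$ in which, cyclically, each reduced word of length 2 over $\tilde A_0$ occurs exactly once.

Let $M=|\Delta|+1$ and let $\Theta$ be the cycle reading $z^M$. A vertex of $\Theta$ satisfies $\In(p)=\{x,y\}$ when it lies in the middle of a factor $x\bar y$ or $y\bar x$. Hence
\begin{equation}\label{eq: equidistribution}
\text{each 2-element subset of $\tilde A_0$ is the set $\In(p)$ of exactly $2M$ vertices of $\Theta$.}
\end{equation}
Number the vertices of $\Theta$ consecutively from $0$. Let $o_i$ be the vertex $i$ for $0\le i<m$, and let $o_m$ be the vertex $m+1$. Since $m>|z|$, some $o_i$ has $\In(o_i)=\{a,\bar a\}$ and another one has $\In(o_i)=\{b,\bar b\}$.

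For a configuration $\gamma=(\gamma_0,\dots,\gamma_m)$, we let $\Gamma(\gamma)$ be the disjoint union of $\Theta$ and $\Delta$, together with a $t$-edge from $o_i$ to $\gamma_i$ for each $i$. This is a cyclically reduced graph of infinite index, of size $\O(s|P|)$, and it is computed in polynomial time from the token system and $\gamma$.

For $u\in F(A_0)$, let $\psi_u$ be the automorphism which fixes $A_0$ and maps $t$ to $t\bar u$. Note that $\psi_{uw}=\psi_w\psi_u$. Since $F(A_0)$ has a trivial centralizer, $\psi_u$ is inner only if $u=1$.

\begin{lemma}\label{lm: level}
The graph $\Gamma(\gamma)$ is minimal. Up to complement, its level descriptors are the pairs $(\{\bar x,t\},\bar x)$ such that $\gamma\cdot x$ is defined. Such a descriptor defines the automorphism $\psi_x$, and $\psi_x\Gamma(\gamma)=\Gamma(\gamma\cdot x)$.
\end{lemma}

\begin{proof}
Let $(Y,v)$ be a descriptor and let $y=|Y\cap\tilde A_0|$. Put
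\[
D=\cut(\Gamma(\gamma),Y)-\dg(\Gamma(\gamma),v)\quad\text{and}\quad D_0=\cut(\Theta,Y)-\dg(\Theta,v).
\]
Each vertex of $\Delta$ contributes at least $-1$ to $D$, and attaching a $t$-edge at $o_i$ lowers the contribution of $o_i$ by at most 1. As $m+1\le|\Delta|$, we have $D\ge D_0-2|\Delta|$. So $D>0$ as soon as $D_0\ge2M$. By~\eqref{eq: equidistribution}, $\cut(\Theta,Y)=2My(q-y)$.

Suppose first that $v\in\{t,\bar t\}$. Then $y=|Y|-1$ lies between $1$ and $q-1$, and $\dg(\Theta,v)=0$. Hence $D_0\ge2M$.

Suppose now that $v\in\tilde A_0$. Again $1\le y\le q-1$, and $\dg(\Theta,v)=2M(q-1)$, so that
\[
D_0=2M(y-1)(q-1-y).
\]
This is at least $2M$ unless $y=1$ or $y=q-1$.

Up to complement, we are left with $Y=\{v\}\cup U$, where $v\in\tilde A_0$ and $U$ is a non-empty subset of $\{t,\bar t\}$. For every vertex $p$ of $\Gamma(\gamma)$, the set $\In(p)$ contains two letters of $\tilde A_0$, so it meets the complement of $Y$. It follows that $D$ is the number of vertices $p$ such that $\In(p)$ meets $U$ and does not contain $v$. Thus $D\ge0$ in all cases, and $\Gamma(\gamma)$ is minimal by Eq.~\eqref{eq: cut} and Theorem~\ref{thm: gersten}.

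If $\bar t\in U$ then $D>0$, because no letter of $\tilde A_0$ belongs to all the sets $\In(o_i)$. If $U=\{t\}$, let $x=\bar v$. Then $D=0$ if and only if $\bar x\in\In(\gamma_i)$ for all $i$, that is, if and only if $\gamma\cdot x$ is defined. In this case, $\tau_{Y,v}=\psi_x$ replaces the $t$-edge from $o_i$ to $\gamma_i$ by a path reading $t\bar x$. The second edge of this path folds onto the edge of $\Delta$ between $\gamma_i\cdot x$ and $\gamma_i$, and the result is $\Gamma(\gamma\cdot x)$.
\end{proof}

\begin{lemma}\label{lm: rigid}
If $\sigma$ is a relabeling and $\sigma\Gamma(\gamma)$ is isomorphic to $\Gamma(\gamma')$, then $\sigma$ is the identity and $\gamma=\gamma'$.
\end{lemma}

\begin{proof}
We are given an isomorphism $\theta$ of the underlying undirected graphs, from $\Gamma(\gamma)$ to $\Gamma(\gamma')$, which changes labels according to $\sigma$. There are $m+1$ edges labeled $t$, and each other letter labels at least $2M(q-1)>m+1$ edges. So $\theta$ preserves the set of $t$-edges. It then preserves $\Theta$, which is the largest component left after their removal, and the set $\{o_0,\dots,o_m\}$.

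These vertices cut $\Theta$ into arcs of successive lengths $1,\dots,1,2,g$, with $g>2$. No non-trivial rotation or reflection preserves this pattern, so $\theta$ is the identity on $\Theta$. Every letter labels an edge incident to $\Theta$, so $\sigma$ is the identity. Finally $\theta$ restricts to an automorphism of $\Delta$, which is trivial, and $\gamma_i=\theta(o_i\cdot t)=\gamma'_i$.
\end{proof}

\begin{proposition}\label{prop: dictionary}
Let $\gamma$ and $\gamma'$ be configurations. The map $u\mapsto\psi_u$ is a bijection from the set of reduced words which label a path from $\gamma$ to $\gamma'$ in $\C$, onto the set of elements of $\Out(F(A))$ which map $\Gamma(\gamma)$ to $\Gamma(\gamma')$.
\end{proposition}

\begin{proof}
If $u$ labels such a path, then $\psi_u\Gamma(\gamma)=\Gamma(\gamma')$ by Lemma~\ref{lm: level}. We saw that distinct reduced words give distinct elements of $\Out(F(A))$.

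Conversely, suppose that $\phi\Gamma(\gamma)=\Gamma(\gamma')$. Both graphs are minimal, so $\phi$ has a factorization as in Eq.~\eqref{eq: factorization}. By Lemma~\ref{lm: level} and induction on $i$, we have $\tau_i=\psi_{x_i}$ and $\tau_i\cdots\tau_1\Gamma(\gamma)=\Gamma(\gamma\cdot x_1\cdots x_i)$, where $x_1\cdots x_k$ labels a path from $\gamma$ in $\C$. Since $\C$ is folded, the reduction $u$ of this word labels a path with the same ends. Now $\phi=\sigma\psi_u$ and $\sigma\Gamma(\gamma\cdot u)=\Gamma(\gamma')$. By Lemma~\ref{lm: rigid}, $\phi=\psi_u$ and $\gamma\cdot u=\gamma'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: pspace}}\label{sec: proof pspace}

By Proposition~\ref{prop: upper}, only hardness remains to be proved. Consider a language in \PSPACE. It is decided by a deterministic one-tape Turing machine, with state set $Q$ and tape alphabet $B$, which always halts and which stays within the cells $1,\dots,\ell$, where $\ell\ge4r^2$ is polynomial in the length of the input. We may assume that there is a single accepting state, with no outgoing instruction, and that the machine enters it only with a blank tape and with its head on cell 1.

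Let $P$ be the disjoint union of the sets
\[
P_i=\{i\}\times B\quad(i\in[\ell])\qquad\text{and}\qquad P_{\ell+1}=Q\times[\ell],
\]
and let $m=\ell+1$. Call a placement \emph{well formed} if $c_i\in P_i$ for all $i$. Such a placement records the contents of the tape, the state and the position of the head.

Suppose that, in state $e$ and reading $x$, the machine writes $x'$, moves by $\epsilon=\pm1$ and enters state $e'$. For each such instruction and each $i$ with $i,i+\epsilon\in[\ell]$, we introduce a rule. It maps $(e,i)$ to $(e',i+\epsilon)$ and $(i,x)$ to $(i,x')$, it is the identity on the $P_j$ with $j\in[\ell]\setminus\{i\}$, and it is undefined elsewhere.

These rules are partial injections. They preserve each $P_i$, and so do their inverses, so the well formed placements make up a union of components of $\T$. On these components the edges are the steps of the machine, and each vertex has at most one outgoing edge.

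Let $c$ describe the machine at the start of its computation on a given input, and let $d$ describe it in the accepting state. Then $d$ is a sink. By Lemma~\ref{lm: sink}, the input is accepted if and only if $c$ and $d$ are in the same component of $\T$. By Proposition~\ref{prop: dictionary}, this holds if and only if $\Gamma(c^{(0)})$ and $\Gamma(d^{(0)})$ are in the same orbit. These graphs have size $\O(\ell^2)$ and are computed in polynomial time.

They are minimal and of infinite index. As the machine halts, the components of $c$ and $d$ contain a sink, so they are trees, and the two stabilizers are trivial by Proposition~\ref{prop: dictionary}. Finally, $a$ is the only letter which can be read from $c^{(0)}$ or from $d^{(0)}$. By Lemma~\ref{lm: level}, each graph has one level descriptor up to complement.\qed

\subsection{Proof of Theorem~\ref{thm: exponential}}

A short product of Whitehead automorphisms can produce very long words, but these have few distinct factors. The next lemma adapts a standard bound on grammar-based compression \cite{Charikar}.

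\begin{lemma}\label{lm: factors}
If $\phi$ is a product of $L$ Whitehead automorphisms and $k\ge2$, then the reduced words $\phi(x)$, $x\in\tilde A$, have altogether at most $4rkL$ distinct factors of length $k$.
\end{lemma}

\begin{proof}
This is clear if $L=0$. If $\tau$ is a Whitehead automorphism, then $\tau(x)$ has length at most 3. So the reduced word $\phi\tau(x)$ is a concatenation of at most three factors of words $\phi(y)$, $y\in\tilde A$. A new factor of length $k$ must overlap one of the two junctions. This gives at most $2(k-1)$ new factors for each of the $2r$ letters $x$.
\end{proof}

We apply this to a binary counter. It consists of a queue of $\ell+1$ symbols from $\{0,1,\#\}$ and a carry $\kappa\in\{0,1\}$. One step removes the first symbol $x$, appends a symbol $x'$ and changes the carry to $\kappa'$, where
\[
(x',\kappa')=(x+\kappa\bmod2,\ x\kappa)\quad\text{if }x\ne\#,\qquad\quad(x',\kappa')=(\#,1)\quad\text{if }(x,\kappa)=(\#,0).
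\]
The counter stops if $(x,\kappa)=(\#,1)$. We start it with the queue $0^\ell\#$ and the carry $1$. It then reads the $\ell$-digit binary expansions of $0,1,\dots,2^\ell-1$, least significant digit first and separated by $\#$, and stops.

Let $P$ be the disjoint union of the sets $P_i=\{i\}\times\{0,1,\#\}$ ($i\in[\ell+1]$) and $P_{\ell+2}=\{0,1\}$, and let $m=\ell+2$. Each of the five pairs $(x,\kappa)\ne(\#,1)$ gives a rule, which maps $(1,x)$ to $(\ell+1,x')$, maps $\kappa$ to $\kappa'$, maps $(i,y)$ to $(i-1,y)$ for all $i\ge2$ and all $y$, and is undefined elsewhere. The placements with one token in each $P_i$ make up a union of components of $\T$, and at most one rule applies to each of them.

Let $c$ be a placement describing the start of the computation. Let $\rho_{j_1},\dots,\rho_{j_T}$ be the rules applied from $c$, and let $d$ be the sink reached. The graphs $\Gamma=\Gamma(c^{(0)})$ and $\Gamma'=\Gamma(d^{(0)})$ have size $\O(\ell)$ since $s=5$. By Lemma~\ref{lm: sink}, the only reduced word which labels a path from $c^{(0)}$ to $d^{(0)}$ is
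\[
u=a^{j_1}\,b\,a^{j_2-j_1}\,b\cdots a^{j_T-j_{T-1}}\,b\,a^{-j_T}.
\]
By Proposition~\ref{prop: dictionary}, the automorphisms $\phi$ such that $\phi\Gamma=\Gamma'$ are those which agree with $\psi_u$ in $\Out(F(A))$. For such a $\phi$, the reduced word $\phi(\bar t)$ contains a cyclic permutation of $u\bar t$ as a factor.

Let $k=5\ell+1$ and $0<N<2^\ell$. Consider the occurrence of $b$ given by the step which reads the symbol $\#$ just before $N$, and the factor of length $k$ of the cyclic word $u\bar t$ which starts there. This factor contains the next $\ell$ occurrences of $b$. The exponents of $a$ between them determine the next $\ell$ rules, and hence $N$. So the cyclic word has at least $2^\ell-1$ distinct factors of length $k$, and $\phi(\bar t)$ has at least $2^\ell-k$. By Lemma~\ref{lm: factors}, $\phi$ is not a product of fewer than $(2^\ell-k)/(4rk)$ Whitehead automorphisms. It remains to take for $\ell$ the largest integer such that $|\Gamma|\le n$.\qed

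\begin{remark}
Infinite index is essential here, at least if $r\ge5$. In that case $\Aut(F(A))$ has property~(T) \cite{KNO,KKN}, so its finite orbits form a family of expanders, as in the work of Lubotzky and Pak \cite{LubotzkyPak}. There are at most $(n!)^r$ graphs of finite index and size $n$. If two of them are in the same orbit, they are therefore related by $\O(n\log n)$ Whitehead automorphisms, and the orbit problem for finite index subgroups is in \NP.
\end{remark}

\section{The case of rank two}\label{sec: two}

We now let $A=\{a,b\}$.

\begin{theorem}\label{thm: rank two}
In the free group of rank two, the orbit problem for finitely generated subgroups of infinite index is solvable in polynomial time. Graph isomorphism reduces in polynomial time to the orbit problem for subgroups of finite index.
\end{theorem}

The first statement is proved in Sections~\ref{sec: farey} and~\ref{sec: twist}, and the second in Section~\ref{sec: finite index}. We use Nielsen's classical description of $\Out(F(A))$, see \cite{LS,FM}: abelianization identifies it with $\GL_2(\Z)$, each of its elements is induced by a homeomorphism of the punctured torus, and each of them preserves the cyclic word $ab\bar a\bar b$ up to inversion. Let $\alpha$ fix $a$ and map $b$ to $ba$, and let $\beta$ fix $b$ and map $a$ to $ab$. In $\Out(F(A))$, the $\tau_{Y,v}$ are $\alpha^{\pm1}$ and $\beta^{\pm1}$.

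\subsection{Shape of the set of minimal graphs}\label{sec: farey}

For words, the predominant role of the powers of $\alpha$ is known from \cite{MS,Khan,CR}. We need the following version for subgroups. Let $\mathcal N$ be the finite set of the automorphisms $\sigma\mu$, where $\sigma$ is a relabeling and $\mu\in\{1,\alpha^{\pm1},\beta^{\pm1}\}$.

\begin{proposition}\label{prop: fan}
If two minimal graphs $\Gamma$ and $\Gamma'$ of infinite index are in the same orbit, then $\alpha^k\nu\Gamma=\nu'\Gamma'$ for some $\nu,\nu'\in\mathcal N$ and $k\in\Z$.
\end{proposition}

\begin{proof}
\emph{Boundary words.} Thicken $\Gamma$ into a surface, using the cyclic order $(a,b,\bar a,\bar b)$ on the outgoing directions at each vertex. Let $W$ be the family of cyclic words read along the boundary components, up to inversion. They are cyclically reduced, and their total length is twice the number of edges of $\Gamma$. The interior of this surface is homeomorphic to the cover of the punctured torus defined by $\Gamma$, and $W$ is the family of loops around its ends. As automorphisms are induced by homeomorphisms, the family associated with $\phi\Gamma$ is $\phi(W)$, after cyclic reduction. Euler characteristic is preserved, so $\phi\Gamma$ is minimal exactly when the total length of $\phi(W)$ is least.

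Suppose that all the words of $W$ are powers of $ab\bar a\bar b$. Then each boundary component either skips no direction at every vertex it meets, or skips two missing directions at every vertex it meets. If all were of the first kind, $\Gamma$ would have finite index. So one of them meets only vertices of valency 2, and $\Gamma$ is a cycle reading a power of $ab\bar a\bar b$. Its orbit is a singleton and we are done. We exclude this case from now on.

\emph{The Farey tessellation.} Its vertices are the primitive vectors of $\Z^2$ up to sign. Its edges are the bases $\{x,y\}$, and such an edge lies in two triangles, with third vertices $x+y$ and $x-y$. Associate with $\phi$ the edge formed by the rows $x,y$ of its matrix. Then $\alpha^k\phi$ has rows $x+ky,y$, and $\beta^k\phi$ has rows $x,y+kx$, while relabelings permute the rows and change their signs.

Let $f(y)$ be the number of letters $b^{\pm1}$ in $\phi(W)$. This depends only on $y$, because $\alpha^k$ cancels no such letter: in a cyclic word $b^{\epsilon_1}a^{n_1}\cdots b^{\epsilon_h}a^{n_h}$ with $\epsilon_i=\pm1$, it replaces each exponent $n_i$ by
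\begin{equation}\label{eq: exponents}
n_i+\tfrac k2(\epsilon_i+\epsilon_{i+1}).
\end{equation}
The total length of $\phi(W)$ is $f(x)+f(y)$. Call an edge \emph{minimal} if this sum is least, and a triangle minimal if its three sides are. Call two edges \emph{adjacent} if they are sides of a common triangle. By Theorem~\ref{thm: gersten}, the minimal edges are connected under adjacency. We claim that there is a vertex $y_0$ such that every minimal edge lies in a triangle containing $y_0$.

If $\{x,y\}$ and $\{x',y\}$ are adjacent minimal edges, then $f(x)=f(x')$. Moreover $f(y)\le f(x)$, since $\{x,x'\}$ is an edge. So $f$ takes the same pair of values on all minimal edges. If these two values differ, all minimal edges share the vertex with the smaller value, and the claim holds.

Suppose that the two values are equal. Then adjacent minimal edges span a minimal triangle. Call an edge \emph{flat} if both its triangles are minimal. If there is no flat edge, the minimal edges lie in a single triangle. Otherwise each minimal edge is equal or adjacent to a flat one, and the flat edges are connected under adjacency. It then suffices to find a vertex common to all the flat edges.

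Let $\{x,y\}$ be the edge of $\phi$. Applying Eq.~\eqref{eq: cut} to the cycles reading $\phi(W)$ shows that $f(x+y)$ and $f(x-y)$ are their total cuts for the sets $\{a,b\}$ and $\{\bar a,b\}$. A vertex between two equal letters counts in both cuts, and any other vertex counts in exactly one. So $f(x+y)+f(x-y)-f(x)-f(y)$ is the number of cyclic occurrences of squares of letters in $\phi(W)$. If the edge is flat there are none, and the letters $a^{\pm1}$ and $b^{\pm1}$ alternate in each word.

If, in addition, one of the edges $\{x\pm y,y\}$ is flat, then the exponents of $b$ alternate in sign: by~\eqref{eq: exponents}, an equality $\epsilon_i=\epsilon_{i+1}$ would produce an exponent $0$ or $\pm2$, and hence a square. Symmetrically, if one of the edges $\{x,y\pm x\}$ is flat, the exponents of $a$ alternate in sign. Both cannot happen, since all the words would be powers of $ab\bar a\bar b$. So a flat edge meets all the adjacent flat edges at the same vertex. By connectedness this vertex is common to all the flat edges, and the claim is proved.

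Now let $\Gamma'=\phi\Gamma$. By the claim, there are $\nu,\nu'\in\mathcal N$ such that $\nu$ and $\nu'\phi$ both have second row $y_0$ and determinant $1$. Then $\nu'\phi=\alpha^k\nu$ in $\GL_2(\Z)$ for some $k$.
\end{proof}

\subsection{Finding the exponent}\label{sec: twist}

The first statement of Theorem~\ref{thm: rank two} follows from minimization \cite{RVW}, Proposition~\ref{prop: fan} and the next result. We have no polynomial bound on $k$, so we determine it by successive congruences, in the spirit of Luks's algorithm \cite{Luks}.

\begin{proposition}\label{prop: twist}
Given cyclically reduced graphs $\Gamma$ and $\Gamma'$ of size at most $n$, one can decide in time polynomial in $n$ whether $\alpha^k\Gamma=\Gamma'$ for some $k\in\Z$.
\end{proposition}

\begin{proof}
A \emph{block} is a component left after deleting the $b$-edges. It is a cycle or a path, possibly of length 0. To obtain $\alpha^k\Gamma$, extend each path block to a bi-infinite line, move the terminal vertex $p$ of each $b$-edge to $p\cdot a^{-k}$, and prune the hanging trees. No $b$-edge is pruned, since the same process with $-k$ restores $\Gamma$.

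Suppose that some path block has both an incoming and an outgoing $b$-edge. Then $|\alpha^k\Gamma|>|k|-n$, and we try all $k$ with $|k|\le2n$.

Otherwise the path blocks are merely translated. Let $\rho$ be the permutation of the vertices which acts as $a$ on the cycle blocks and fixes the other vertices. We consider connected subgraphs $\Lambda$ of $\Gamma$ made of whole blocks and of $b$-edges. Let $\Lambda_k$ be obtained from $\Lambda$ by moving the terminal vertex $p$ of each $b$-edge to $\rho^{-k}(p)$. Then $\alpha^k\Gamma=\Gamma_k$, and $\Lambda_k$ is computed in polynomial time from the binary expansion of $k$.

Fix a base vertex in $\Gamma$ and try each possible base vertex in $\Gamma'$. From now on, subgraphs contain the base vertices and isomorphisms preserve them, so isomorphisms are unique. Call $k$ a \emph{solution} if $\Gamma_k\cong\Gamma'$. An isomorphism $\Lambda_k\to\Lambda_{k'}$ commutes with $\rho$, so the same map is an isomorphism $\Lambda_{k+h}\to\Lambda_{k'+h}$ for every $h$.

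We maintain subgraphs $\Lambda\subseteq\Gamma$ and $\Lambda'\subseteq\Gamma'$, and integers $0\le k_0<d$, such that:
\begin{itemize}
\item there are isomorphisms $\pi\colon\Lambda_d\to\Lambda$ and $\theta\colon\Lambda_{k_0}\to\Lambda'$;
\item each solution $k$ lies in $k_0+d\Z$, and the isomorphism $\Gamma_k\to\Gamma'$ maps $\Lambda_k$ onto $\Lambda'$.
\end{itemize}
Initially $\Lambda$ and $\Lambda'$ are the blocks of the base vertices, $k_0=0$ and $d=1$. If these blocks are not isomorphic, there is no solution.

Suppose that $\Lambda\ne\Gamma$. Color the blocks of $\Lambda$ by their $\pi$-orbits, and carry these colors to $\Lambda'$ by $\theta$. Color the other blocks of $\Gamma$ and $\Gamma'$ with new colors, one for each isomorphism type. If $k=k_0+di$ is a solution, the isomorphism $\Gamma_k\to\Gamma'$ restricts to $\theta\pi^i$ on $\Lambda_k$, so it preserves colors. Choose a $b$-edge which is not in $\Lambda$ but has an end in $\Lambda$, say from color $\chi_1$ to color $\chi_2$. Let $\Lambda^+$ and $\Lambda'^+$ be obtained from $\Lambda$ and $\Lambda'$ by adding all the $b$-edges from color $\chi_1$ to color $\chi_2$, with the blocks that they meet. Each solution gives an isomorphism $\Lambda^+_k\to\Lambda'^+$.

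Let $e$ be the least positive integer such that $\Lambda^+_{de}\cong\Lambda^+$. We show that $e\le n^3$. A power of $\pi$ which fixes a vertex fixes its block pointwise, and hence all the blocks of the same color. So $\pi$ has order $e_j\le n$ on the vertices of color $\chi_j$; we put $e_j=1$ if $\chi_j$ is a new color. Also $\rho$ has order $e_3\le n$ on the vertices of color $\chi_2$. For $h=e_1e_2e_3$, the added edges are the same in $\Lambda^+_{dh}$ and in $\Lambda^+$. Their ends are fixed by the map which is $\pi^h$ on $\Lambda$ and the identity on the added blocks. This map is therefore an isomorphism $\Lambda^+_{dh}\to\Lambda^+$, and $e\le h\le n^3$.

Thus we find $e$ by trial, and likewise an integer $0\le i<e$ such that $\Lambda^+_{k_0+di}\cong\Lambda'^+$. If there is no such $i$, there is no solution. Otherwise $i$ is unique by the minimality of $e$, and we continue with $\Lambda^+$, $\Lambda'^+$, $k_0+di$ and $de$.

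After at most $n$ steps we have $\Lambda=\Gamma$, and the integers involved have $\O(n\log n)$ digits. There is then a solution if and only if $\Lambda'=\Gamma'$.
\end{proof}

\subsection{Subgroups of finite index}\label{sec: finite index}

We prove the second statement of Theorem~\ref{thm: rank two}. Conjugacy classes of finite index subgroups correspond to connected finite covers of the torus $\R^2/\Z^2$, branched at most over $0$. Two of them are in the same orbit if and only if some homeomorphism between the covers lies over an element of $\GL_2(\Z)$. The idea of marking points in a moving fiber of a three-point cover is borrowed from Diaz, Donagi and Harbater \cite{DDH}; see also \cite{EM}.

\medskip\noindent{\bf The construction.}
Let $G$ be a simple graph on $[m]$ with at least one edge, seen as a subset of the set $\Omega$ of 2-element subsets of $[m]$. After taking three disjoint copies and adding isolated vertices, we may assume that $|G|$ is divisible by 3 and that $m\ge9$ is odd.

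Let $E=\R^2/2\Z^2$, a cover of degree 4 of $\R^2/\Z^2$, and let $s_0,\dots,s_3$ be its points above $0$. The quotient $S=E/\pm1$ is a sphere, and $E\to S$ is a double cover branched at the $s_i$, which we also view as points of $S$. Choose an $m$-cycle $\sigma_1$, an $(m-1)$-cycle $\sigma_2$ and a transposition $\sigma_3$ with product 1. They generate the symmetric group $\mathfrak S_m$. Let $C\to S$ be the cover with fiber $\Omega$ over $s_0$, branched over $s_1,s_2,s_3$ with these monodromies. The numbers of cycles of $\sigma_1,\sigma_2,\sigma_3$ on $\Omega$ are
\[
\frac{m-1}2,\qquad\frac{m+1}2,\qquad|\Omega|-(m-2).
\]
Their sum is $|\Omega|+2$, so $C$ is a sphere by the Riemann--Hurwitz formula. Since 3 divides $|G|$, there is a unique homomorphism $H_1(C\setminus G)\to\Z/3\Z$ which maps each small positive loop around a point of $G$ to $1$. Let $D_G\to C$ be the associated branched cover.

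Pull back $D_G\to C\to S$ to $E$ outside the $s_i$, and fill in the punctures. This gives covers $X_G\to Z\to E$. The cover $Z\to E$ does not depend on $G$. It is unbranched over $s_0$, with fiber $\Omega$. Its monodromy group has index at most 2 in $\mathfrak S_m$, so $Z$ is connected. The cyclic cover $X_G\to Z$ is branched exactly over the points of $G\subseteq\Omega$, so $X_G$ is connected as well. As a cover of $\R^2/\Z^2$, it defines a subgroup of index $12|\Omega|$, whose Stallings graph is computed in polynomial time by linear algebra modulo 3. Let $G'$ be another such graph on $[m]$. We show that $X_G$ and $X_{G'}$ are in the same orbit if and only if $G\cong G'$.

\medskip\noindent{\bf Isomorphic graphs give the same orbit.}
Let $G'=g(G)$ with $g\in\mathfrak S_m$. Drag $s_0$ along a loop with monodromy $g$, by an isotopy of $S$ which fixes $s_1,s_2,s_3$. The resulting homeomorphism $h$ of $S$ fixes the four points. It lifts to an orientation-preserving homeomorphism of $C$ which maps $G$ to $G'$, and hence to a homeomorphism $D_G\to D_{G'}$. Up to an isotopy fixing the $s_i$, the map $h$ is induced by an affine map of $E$ which preserves $\{s_0,\dots,s_3\}$ \cite[Sec.~2.2.5]{FM}. Pulling back gives a homeomorphism $X_G\to X_{G'}$ over this affine map, and therefore over an element of $\GL_2(\Z)$.

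\medskip\noindent{\bf The orbit determines the graph.}
Let $h\colon X_G\to X_{G'}$ be a homeomorphism over an element of $\GL_2(\Z)$. Since $X_G$ is connected, $h$ lies over an affine map of $E$ which permutes the $s_i$. The largest ramification indices of $X_G\to E$ over $s_0,s_1,s_2,s_3$ are respectively $3$, $m$, $\frac{m-1}2$ and $1$, the last three being the longest cycle lengths of the $\sigma_i^2$ on $\Omega$. So this affine map fixes $s_0$.

In the monodromy group of $X_G\to E$, consider the normal subgroup generated by a loop around $s_0$. It acts trivially on a fiber of $Z\to E$, and it is transitive on one fiber of $X_G\to Z$, hence on each. So its orbits are the fibers of $X_G\to Z$, and the same holds for $G'$. It follows that $h$ descends to a homeomorphism of $Z$.

This homeomorphism induces a permutation $g$ of $\Omega$. It maps $G$ to $G'$, because these are the branch points, and it normalizes the monodromy group of $Z\to E$. That group has two orbits on pairs of distinct elements of $\Omega$, the intersecting pairs and the disjoint pairs, and they have different sizes since $m\ne7$. So $g$ is an automorphism of the line graph of the complete graph on $[m]$. By Whitney's theorem \cite{Whitney}, it is induced by a permutation of $[m]$, and $G\cong G'$.\qed

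\section{Application to stabilizers and homomorphisms}

Gersten's method also computes the stabilizer of a subgroup \cite{Gersten}. For a strictly minimal graph, and hence generically \cite{BNW}, Eq.~\eqref{eq: factorization} shows that the stabilizer in $\Out(F(A))$ consists of relabelings. In general, even its triviality is hard to decide.

\begin{proposition}
For each fixed $r\ge3$, it is \PSPACE-hard to decide whether a finitely generated subgroup of $F(A)$ is mapped onto itself by a non-inner automorphism.
\end{proposition}

\begin{proof}
To the token system of Section~\ref{sec: proof pspace}, add the rule which is the identity on the entries of $d$ and is undefined elsewhere. On well formed placements, this only adds a loop at $d$. The component of $c$ now has a cycle if the input is accepted, and it is still a tree otherwise. By Proposition~\ref{prop: dictionary}, the stabilizer of $\Gamma(c^{(0)})$ in $\Out(F(A))$ is non-trivial exactly in the first case.
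\end{proof}

Say that two homomorphisms $f,g\colon F(X)\to F(A)$ are \emph{equivalent} if they differ by changes of bases in the source and the target, that is, if $g=\phi f\chi$ for some automorphisms $\phi$ and $\chi$. For free abelian groups, the Smith normal form decides the analogous question in polynomial time.

\begin{proposition}
For each fixed $r\ge3$, it is \PSPACE-complete to decide, given a finite set $X$ and homomorphisms $f,g\colon F(X)\to F(A)$, whether $f$ and $g$ are equivalent.
\end{proposition}

\begin{proof}
By Nielsen reduction \cite[Proposition I.2.12]{LS}, $F(X)$ has a basis of which one part is mapped by $f$ bijectively onto a basis of the image of $f$, and the other part to 1. So two homomorphisms with the same image differ by an automorphism of $F(X)$. Hence $f$ and $g$ are equivalent if and only if their images are in the same orbit. Any two finitely generated subgroups arise as such images, by padding their lists of generators with trivial words, and Theorem~\ref{thm: pspace} applies.
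\end{proof}

\end{document}
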